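\documentclass[11pt]{amsart}
\usepackage[margin=2.8cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Q}{\mathbb Q}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\Qb}{\overline{\Q}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\fq}{\mathfrak q}
\newcommand{\fQ}{\mathfrak Q}
\newcommand{\fS}{\mathfrak S}
\newcommand{\fn}{\mathfrak n}
\newcommand{\cO}{\mathcal O}
\newcommand{\cS}{\mathcal S}
\newcommand{\cF}{\mathcal F}
\newcommand{\cL}{\mathcal L}
\newcommand{\cN}{\mathcal N}
\newcommand{\cV}{\mathcal V}
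\newcommand{\cX}{\mathcal X}
\newcommand{\sR}{\mathscr R}
\newcommand{\sL}{\mathsf L}
\newcommand{\an}{\mathrm{an}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\red}{red}
\DeclareMathOperator{\cor}{cor}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\pr}{pr}
\DeclareMathOperator{\tw}{tw}

\begin{document}

\title[Derived Hecke algebras over number fields]
{The derived Hecke algebra \\ for dihedral forms over number fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove Venkatesh's rationality conjecture on derived Hecke operators for two
families of cusp forms on $\GL_2$. The first consists of all dihedral forms
occurring in singular cohomology with constant coefficients, over an arbitrary
number field. The second consists of all Hilbert forms of parallel weight one,
over a field other than $\Q$, induced from a totally real quadratic extension.
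In every degree, the derived Hecke operators are the reductions of one rational
action of the exterior algebra on the dual of a unit group. The rank of this
group is arbitrary and the ramification is unrestricted. The proof uses an
integral theta kernel, obtained from the coherent cohomology of an indefinite
line bundle on an abelian scheme.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

A cuspidal system of Hecke eigenvalues for $\GL_2$ over a number field $F$ can
occur in several cohomological degrees at once. In singular cohomology this
happens as soon as $F$ has a complex place, and in coherent cohomology it happens
for Hilbert modular forms of weight one. In both situations the multiplicities
are proportional to the binomial coefficients $\binom{\delta}{j}$, for some
integer $\delta$. Venkatesh \cite{V} introduced derived Hecke operators, which
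raise the degree but exist only with torsion coefficients. He conjectured that
they are all reductions of one action on rational cohomology, by the exterior
algebra on the dual of a motivic cohomology group of rank $\delta$. The
archimedean counterpart is formulated in \cite{PV}, and the coherent versions are
due to Harris and Venkatesh \cite{HV} and to Horawa \cite{Ho}.

For cusp forms on $\GL_2$, the published proofs that we know of concern weight
one forms on the modular curve, where $\delta=1$. Darmon, Harris, Rotger and
Venkatesh \cite{DHRV} treated dihedral forms with restricted ramification.
Lecouturier \cite{Le} obtained more cases up to sign, and R.~Zhang \cite{Zh}
settled all imaginary dihedral forms. In singular cohomology, the Taylor--Wiles
method produces free $p$-adic actions under suitable hypotheses
\cite{V,GV,Mo}, but it does not address their rationality. This article proves
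the conjecture for two families of cusp forms, one in each cohomology theory, in
which $\delta$ takes arbitrarily large values.

\subsection{The Shimura class}\label{ss:shimura}

Let $n=[F:\Q]$. Let $M/F$ be a quadratic extension, with nontrivial automorphism
$\sigma$ and quadratic character $\eta$, and let $\psi$ be an algebraic Hecke
character of $M$ with values in a number field $L$. Write $\pi$ for the
associated dihedral representation of $G=\GL_2$ over $F$. It is normalised so
that $T_\fq$ has eigenvalue $\psi(\fQ)+\psi(\fQ')$ at an unramified split prime
$\fq=\fQ\fQ'$. We consider two cases, in both of which $\pi$ is cuspidal.

\begin{itemize}
\item[(B)] \emph{The Betti case.} The field $F$ is arbitrary, and
$\psi((a))=\prod_{\tau\in\Sigma}\bar\tau(a)$ for $a$ congruent to $1$ modulo the
conductor. Here $\Sigma$ is a set of complex embeddings of $M$ whose complement
equals both $\overline\Sigma$ and $\Sigma\sigma$. These $\pi$ are exactly the
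dihedral cuspidal representations occurring in cohomology with constant
coefficients.
\item[(C)] \emph{The coherent case.} The fields $F\neq\Q$ and $M$ are totally
real, and $\psi$ has finite order, with opposite signs at the two places above
each real place of $F$. Then $\pi$ is generated by a Hilbert form of parallel
weight one.
\end{itemize}

Let $N$ be an integer divisible by $6$, by the discriminant of $M$ and by the norm
of the conductor of $\psi$. Let $K\subset G(\A_f)$ be a sufficiently small compact
open subgroup, equal to $\GL_2(\cO_v)$ at all $v\nmid N$, and put
\[
Y(K)=G(F)\backslash G(\A)/K_\infty F_\infty^\times K,
\]
where $K_\infty$ is the standard maximal connected compact subgroup.

In case (B), set $R=\cO_L$, and let $H^*(K,A)$ denote the singular cohomology of
$Y(K)$ with coefficients in a ring $A$. In case (C), set $R=\cO_L[1/N]$ and
$H^*(K,A)=H^*(X(K)_A,\omega)$. Here $X(K)$ is a smooth toroidal compactification
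of the Hilbert modular scheme over $\Z[1/N]$, and $\omega$ is the line bundle of
parallel weight one. The Hecke action on $\omega$ may be twisted by an integral
power of $|\det|$, and we normalise it so that $\pi$ occurs. This choice has no
effect on the operators below.

A \emph{triple} $i=(\fq,p^\nu,\log)$ consists of a prime $\fq\nmid N$ of $F$, of
norm $q$, a prime power $p^\nu$ dividing $q-1$, and a homomorphism
$\log:\F_\fq^\times\to\Z/p^\nu$. The character
$\left(\begin{smallmatrix}a&b\\c&d\end{smallmatrix}\right)\mapsto\log(a/d)$ of
$K_0(\fq)$ defines a cyclic covering, and hence the \emph{Shimura class}
\[
\fS\in H^1(Y(K_0(\fq)),\Z/p^\nu).
\]
In case (C) this covering extends to an \'etale covering of the compactification
away from $Nq$, and $\fS$ acts on coherent cohomology through $\Z/p^\nu\to\cO$;
see \cite[\S3]{HV} and \cite[\S3]{Ho}. Let $\varpi$ be a uniformiser at $\fq$ and
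let $h=\mathrm{diag}(1,\varpi)\in G(F_\fq)$. The derived Hecke operator of the
triple is
\[
D_i:H^k(K,R/p^\nu)\longrightarrow H^{k+1}(K,R/p^\nu),\qquad
D_i(x)=\Tr^{K_0(\fq)}_K(\fS\cup hx).
\]
Omitting $\fS$ from this formula gives $T_\fq$.

\subsection{The main result}

Let $U$ be a torsion-free subgroup of finite index in the group of units $u$ of
$M$ with $uu^\sigma=1$, and put $U^\vee=\Hom(U,R)$. The rank $\delta$ of $U$ is
the number of complex places of $F$ in case (B), and it is $n$ in case (C). In
both cases the $\pi$-part $H^*(K,L)_\pi$ lies in degrees $n-\delta,\dots,n$.

The adjoint representation of $\pi$ is $\eta\oplus\mathrm{Ind}(\psi/\psi^\sigma)$,
and $U\otimes\Q$ is the motivic cohomology group of the first summand. The second
summand contributes no units in case (C), where it is totally odd. In case (B) it
is critical, and is expected to contribute nothing; we will not need to know this.

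For a triple $i$, pairing with the Frobenius element as in \cite{V,HV} gives a
homomorphism $\red_i:U\to R/p^\nu$. It is zero if $\fq$ is inert in $M$. If
$\fq=\fQ\fQ'$ splits, it is
\begin{equation}\label{eq:red}
\red_i(u)=\bigl(\psi(\fQ)-\psi(\fQ')\bigr)
\bigl(\log(u\bmod\fQ)-\log(u\bmod\fQ')\bigr).
\end{equation}
In the form used in \cite{HV,DHRV}, which is uniform in $p$, the conjecture reads
as follows.

\begin{conjecture}\label{conj}
There are an $L$-linear action $\star$ of $\bigwedge^*(U^\vee\otimes\Q)$ on
$H^*(K,L)_\pi$, with $U^\vee$ raising degrees by one, and an integer $m\geq1$,
with the following property. Let $x\in H^*(K,R)$ have image in $H^*(K,L)_\pi$, let
$i$ be any triple, and let $\lambda\in U^\vee$ lift $\red_i$. Then
$m\,\lambda\star x$ is the image of a class $y\in H^*(K,R)$ such that
\[
m\cdot D_i(x)=y\qquad\text{in }H^*(K,R/p^\nu).
\]
\end{conjecture}

\begin{theorem}\label{thm:main}
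Conjecture \ref{conj} holds in cases \textup{(B)} and \textup{(C)}. The action
$\star$ is unique, and $H^*(K,L)_\pi$ is freely generated over
$\bigwedge^*(U^\vee\otimes\Q)$ by its part of degree $n-\delta$.
\end{theorem}

For example, let $F$ be imaginary quadratic, and let $\pi$ come from an elliptic
curve over $\Q$ with complex multiplication by a different field. Then $Y(K)$ is a
hyperbolic $3$-manifold. Up to a bounded denominator, every derived Hecke operator
$H^1\to H^2$ on the $\pi$-part is one fixed rational isomorphism, multiplied by the
value of \eqref{eq:red} on a fixed power of the fundamental unit of the real
quadratic subfield of $M$.

\begin{remark}
By Lemma \ref{lem:cheb}, the functionals $\red_i$ of a given modulus generate
$U^\vee/p^\nu$ up to bounded index. So the $p$-adic limits of combinations of the
$D_i$ span exactly $U^\vee\otimes\Q_p$, they generate the $\pi$-part from its
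lowest degree, and their rational subspace preserves rational cohomology. This is
how the conjecture is phrased in \cite{V}. No hypothesis on the residual
representation is needed, and in case (B) every prime $p$ is allowed. An
automorphism of $L$ fixing the Hecke eigenvalues sends $\psi$ to $\psi$ or
$\psi^\sigma$, and so multiplies $\red$ by a sign. By uniqueness, $\star$ descends
to the Hecke field once $U^\vee$ is twisted by this sign.
\end{remark}

The two families share the feature that the relevant units lie in $M$. We prove
nothing here about exotic forms of weight one, about weight one forms induced from
an extension that is not totally real, or about non-dihedral forms. We also do not
estimate $m$.

\subsection{Inert primes}

When $\fq$ is inert, the theorem asserts that $D_i$ vanishes on the $\pi$-part up
to bounded torsion. The analogous vanishing in \cite[\S1.3]{DHRV} comes from the
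sign of a functional equation. Here it is deduced from the split case. We show that
$D_i$ must be the action of some element of $U^\vee$, and that twisting by $\eta$
and duality force this element to be zero.

\subsection{Outline of the paper}

The method of \cite{DHRV} converts the derived Hecke operator into a linear form
on weight two forms, and identifies it through the Eisenstein ideal. We do not use
that ideal. Instead we show that the theta correspondence itself is integral, and
that it intertwines derived Hecke operators. Let $T$ be the norm one torus of
$M/F$. There are three steps.

\begin{enumerate}
\item The theta kernel for $\SL_2\times T$ is a cohomology class of degree $n$.
Integrating it over the cycles of the torus gives classes
$\Theta(\phi,c)$ of degree $n-j$, indexed by Schwartz functions $\phi$ and by
$c\in\bigwedge^jU$. These generate the $\pi$-part (\S\ref{sec:theta}).
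\item The kernel is integral. The group $\SL_2\times T$ acts by isogenies on
abelian schemes $A$ of dimension $2n$, preserving a line bundle $\cL$ whose
cohomology lies in degree $n$. Restriction to the zero section is an equivariant
morphism $H^n(A,\cL)[-n]\to\cO$, and this morphism is the theta kernel
(\S\ref{sec:integral}).
\item At a split prime, an identity in the cohomology of the finite group
$\SL_2(\F_\fq)\times\F_\fq^\times$ moves the Shimura class from $\SL_2$ to $T$,
where it becomes the discrete logarithm of units (\S\ref{sec:trace}).
\end{enumerate}
Section \ref{sec:proof} treats the inert primes and completes the proof.

The second step belongs to an existing circle of ideas. Kings and Sprang
\cite{KS} obtained classes in the cohomology of arithmetic groups from the
equivariant coherent cohomology of CM abelian schemes. Kallal \cite{Ka} studies
the equivariant cohomology of indefinite line bundles on powers of Tate curves,
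and announces an algebraic theory of Kudla--Millson theta functions, developed
jointly with Venkatesh. Our kernel in case (C) is a construction of that kind,
although we do not use their results. The differential forms of
\S\ref{sec:theta} are modelled on those of Kudla and Millson \cite{KM} and of
Mathai and Quillen \cite{MQ}.

\subsection{Notation}\label{ss:notation}

Put $Z=\overline\Z$ in case (B) and $Z=\overline\Z[1/N]$ in case (C). A subscript
$N$ denotes a product over the places dividing $N$. Levels are maximal away from
$N$, except at an auxiliary prime $\fq$ when one is present. Put
\[
\cV=\varinjlim_K H^*(K,\Qb)_\pi .
\]
This is a module for the group $\widehat G$, defined as
$G(F_N)\times\pi_0(G(F_\infty))$ in case (B) and as $G(F_N)$ in case (C). For a
split prime $\fq=\fQ\fQ'$ we write $\alpha=\psi(\fQ)$, $\beta=\psi(\fQ')$ and
$\sL=\cO_\fq^2$. The numbers $\alpha,\beta$ are units of $Z[1/q]$.

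We assume that the primes above $N$ generate the narrow class groups of $F$ and
$M$, and that $T(F_N)$ surjects onto the class group of $T$. This costs nothing.
Enlarging $N$ discards finitely many primes $\fq$, which are recovered by
multiplying $m$ by $\prod(q-1)$. In case (C) it also discards finitely many $p$.
These are recovered by making two enlargements by coprime factors, since the two
resulting actions agree by uniqueness.

Let $\cX$ be the symmetric space of $\SL_2(F_\infty)$, and write
$Y_\Gamma=\Gamma\backslash\cX$ for a neat congruence subgroup $\Gamma$ of
$\SL_2(F)$. In case (C), $Y_\Gamma$ is a component of a moduli space of
Hilbert--Blumenthal abelian schemes, and we use the same symbol for its model over
$Z$ or $Z[1/q]$. The coefficient sheaf $\cF$ is the constant sheaf in case (B) and
$\omega$ in case (C). Finally, $\cX_T$ is the quotient of $T(F_\infty)$ by its
maximal compact subgroup. By Dirichlet's theorem, $\cX_T=U\otimes\R$.

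\section{Dihedral classes as theta lifts}\label{sec:theta}

The purpose of this section is to express every class in $\cV\otimes\C$ through
one theta kernel.

\subsection{Setup on the Weil representation}\label{ss:weil}

Let $W=M\otimes_FF^2=M\oplus M$, with the alternating form
\[
E(x,y)=\Tr_{M/\Q}(x_1y_2^\sigma-x_2y_1^\sigma).
\]
It is preserved by the pairs $(g,t)\in G\times\mathrm{Res}_{M/F}\mathbb G_m$ with
$\det(g)\,tt^\sigma=1$, and in particular by $\SL_2\times T$. The adelic
Heisenberg group of $(W,E)$ acts on $\cS(\A_M)$ by the Schr\"odinger representation
$\varrho$, with $M\oplus0$ acting by translations and $0\oplus M$ by characters.
The pairs $(g,t)$ act by the Weil representation $r$. The distribution
$\Xi(\varphi)=\sum_{x\in M}\varphi(x)$ is invariant under the rational points of
both groups. At a finite place $v\nmid N$, the \emph{standard} Schwartz function is
the characteristic function of $\cO_{M,v}$.

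Suppose that $v$ splits into places $V,V'$. Then $W_v=W_V\oplus W_{V'}$ with
$W_V=F_v^2$. A partial Fourier transform identifies $\cS(M_v)$ with $\cS(F_v^2)$,
in such a way that $W_V$ acts by translations, $W_{V'}$ acts by characters, and
\begin{equation}\label{eq:linear}
r(g,t)\varphi(w)=|\det(t_Vg)|_v^{-1/2}\,\varphi\bigl((t_Vg)^{-1}w\bigr).
\end{equation}
At a split prime $\fq\nmid N$ we always use this model, with $V=\fQ$. The standard
function is then $1_\sL$.

View $\psi$ as an id\`ele class character, put $\tilde\psi=\psi|\cdot|^{1/2}$, and
let $\chi$ be the restriction of $\psi$ to $T(F_\infty)$. Thus
$\chi(t)=\prod_{\tau\in\Sigma}\tau(t)$ in case (B), and $\chi$ is the product of the
sign characters in case (C). Let $G^+$ denote, locally or adelically, the subgroup
of $G$ whose determinants are norms from $M$. For $g\in G^+(\A)$, choose $t_g$ with
$\det(g)\,t_gt_g^\sigma=1$ and put
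\[
\vartheta(\varphi)(g)=\int_{T(F)\backslash T(\A)}
\Xi\bigl(r(g,t_gt)\varphi\bigr)\,\tilde\psi(t_gt)^{-1}\,dt,
\]
where $dt$ has total mass one. This extends to a left $G(F)$-invariant function on
$G(\A)$ that vanishes where $\eta\circ\det=-1$.

We use the following facts from \cite[\S\S1, 4--6, 12]{JL}. The image of $\vartheta$
is an irreducible representation $\pi^+=\bigotimes\pi_v^+$ of $G^+(\A)$, and $\pi$
is the direct sum of its translates by $G(\A)/G^+(\A)$. The map $\vartheta$ is a
tensor product of local maps $\vartheta_v$, which send standard functions to
nonzero spherical vectors. At an archimedean place, $\vartheta_v(\varphi)$ is
nonzero whenever the function $\int_{T(F_v)}r(t)\varphi\cdot\chi_v(t)^{-1}dt$ is
nonzero, in the Schr\"odinger model or, at a complex place, in the model
\eqref{eq:linear}.

By definition,
\begin{equation}\label{eq:translate}
g\cdot\vartheta(\varphi)=\tilde\psi(t_g)^{-1}\,\vartheta(r(g,t_g)\varphi).
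\end{equation}
Let $\fq$ be split and let $\varphi$ be a Schwartz function away from $\fq$. Apply
\eqref{eq:linear} and \eqref{eq:translate} first to $g=h$, $t_g=(1,\varpi^{-1})$, and
then to $g=1$, $t_g=(\varpi,\varpi^{-1})$. This gives
\begin{equation}\label{eq:satake}
h\cdot\vartheta(\varphi\otimes1_\sL)=\beta\,\vartheta(\varphi\otimes1_{h\sL}),
\qquad
\vartheta(\varphi\otimes1_{\varpi\sL})
=\frac{\alpha}{q\beta}\,\vartheta(\varphi\otimes1_\sL).
\end{equation}
The $q+1$ translates of $1_{h\sL}$ add up to $1_\sL+q1_{\varpi\sL}$. So $T_\fq$ acts
by $\alpha+\beta$, in agreement with our normalisation.

\subsection{Statement of the results}

Give $W\otimes\R$ a complex structure $J$ as follows. In case (B), $J$ is the
element of $T(F_\infty)$ with $\tau(J)=\sqrt{-1}$ for $\tau\in\Sigma$. In case (C),
$J\in\SL_2(F_\infty)$ is the complex structure attached to a variable point of
$\cX$. In both cases $J$ preserves $E$, and the resulting hermitian form has
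signature $(n,n)$. In case (B) this is because $M\oplus0$ is a $J$-stable Lagrangian
subspace. In case (C) it is because the norm form has signature $(1,1)$ at each real
place.

Let $\fn\subset W\otimes\C$ be the antiholomorphic tangent space. It is isotropic, so
it acts on $\cS(M_\infty)$ by commuting operators. Form the Koszul complex
\[
C^\bullet=\cS(M_\infty)\otimes\textstyle\bigwedge^\bullet\fn^* .
\]
In an orthogonal basis, it is a completed tensor product of $2n$ complexes
$\frac{d}{dx}\pm x:\cS(\R)\to\cS(\R)$, with $n$ of each sign. Each of these is
homotopy equivalent to a line, placed in degree $0$ or $1$. So the cohomology of
$C^\bullet$ is a line in degree $n$. In case (C), the $C^\bullet$ form a homogeneous
complex of bundles on $\cX$.

Let $\Omega^\bullet$ be the de Rham complex of $\cX_T\times\cX$ in case (B). In case
(C), let it be the product of the de Rham complex of $\cX_T$ and the Dolbeault
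complex of $\omega$ on $\cX$. Let $H_\infty^*=\bigotimes_vH^*_v$ be the corresponding
relative Lie algebra cohomology of $\pi_\infty^+$ for the group $\SL_2(F_\infty)$.
In case (B), $H^*_v$ is a line in degree $1$ if $v$ is real, and a sum of two lines in
degrees $1$ and $2$ if $v$ is complex. In case (C), it is a sum of two lines in degrees
$0$ and $1$, given by the vectors of weight $1$ and $-1$. The complexes computing these
spaces have zero differential \cite[II.3]{BW}, \cite{Hr}.

\begin{proposition}\label{prop:cocycle}
There is a cocycle $\Phi=\sum_k\Phi_k$, with $\Phi_k\in\Omega^k\otimes C^{n-k}$, that
transforms by $\chi$ under $\SL_2(F_\infty)\times T(F_\infty)$ and has the following
properties.
\begin{enumerate}
\item At every point, $\Phi_0$ generates the cohomology of $C^\bullet$.
\item For $c\in\bigwedge^j(U\otimes\C)$, let $\Phi_c$ be the form on $\cX$ obtained by
contracting $\Phi_n$ with the constant multivector $c$ on $\cX_T$. Then
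$c\mapsto\vartheta_\infty(\Phi_c)$ is an isomorphism
$\bigwedge^j(U\otimes\C)\simeq H_\infty^{n-j}$.
\end{enumerate}
\end{proposition}

For $\phi\in\cS(\A_{M,f})$, let $\Theta(\phi,c)$ be the cohomology class of the cuspidal
differential form $\vartheta(\phi\otimes\Phi_c)$. An element of $\cS(M_N)$ is always
extended by standard functions away from $N$, and then
$\Theta(\phi,c)\in\cV^{n-j}\otimes\C$.

Suppose that $\phi$ is fixed by $\Delta=\Gamma\times U'$, where $U'\subset U$ has finite
index and $\chi(U')=1$. Then $\Xi(\phi\otimes\Phi_n)$ is a closed form on
\[
Y_\Delta=(U'\backslash\cX_T)\times Y_\Gamma .
\]
Denote its class by $\theta^\an(\phi)$. For $c\in H_j(U',\Z)=\bigwedge^jU'$, write
$c\backslash-$ for the slant product, which integrates a class on $Y_\Delta$ over $c$.

\begin{proposition}\label{prop:classes}
\begin{enumerate}
\item The $\widehat G$-translates of the classes $\Theta(\phi,c)$, with
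$\phi\in\cS(M_N)$, span $\cV\otimes\C$. There is a $\widehat G$-equivariant isomorphism
\[
(\cV^n\otimes\C)\otimes\textstyle\bigwedge^jU\simeq\cV^{n-j}\otimes\C,\qquad
\Theta(\phi,1)\otimes c\mapsto\Theta(\phi,c).
\]
The module $\cV^n\otimes\C$ is $\pi_N\otimes\C[\pi_0(G(F_\infty))]$ in case
\textup{(B)}, and $\pi_N$ in case \textup{(C)}.
\item Let $K_T\subset T(\A_f)$ be a compact open subgroup, maximal away from $N$, that
fixes $\phi$ and lies in the kernel of $\psi$. Let $t_1,\dots,t_e\in T(F_N)$ represent
$T(F)\backslash T(\A_f)/K_T$, and put $U'=U\cap K_T$. Then, for $\Gamma$ fixing $\phi$,
\begin{equation}\label{eq:restrict}
\Theta(\phi,c)|_{Y_\Gamma}=c\backslash\theta^\an(\phi_\psi),\qquad
\phi_\psi=\frac1e\sum_{k=1}^e\psi(t_k)^{-1}r(t_k)\phi .
\end{equation}
\end{enumerate}
\end{proposition}

\subsection{Proof of Proposition \ref{prop:cocycle}}

We take $\Phi$ to be a product of cocycles $\Phi_v$, one for each archimedean place of
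$F$. When $T$ splits at $v$, let $s$ be a coordinate on the corresponding line in
$\cX_T$, and write the component of $\Phi_v$ in $C^0_v$ as $\Phi_v'+ds\wedge\Phi_v''$.
Otherwise call this component $\Phi'_v$. For (2) it suffices to show that $\vartheta_v$
kills neither $\Phi'_v$ nor $\Phi''_v$.

\medskip\noindent\emph{A real place in case \textup{(B)}.}
Identify $M_v$ with $\C$ by $\tau\in\Sigma$. Then $\fn$ acts on $\cS(\C)$ by
$\partial/\partial\bar x$ and by multiplication by $x$. A $1$-cocycle is a pair
$(f_1,f_2)$ with $xf_1=\partial f_2/\partial\bar x$. The functional $f_2(0)$ kills the
coboundaries, and it is nonzero on the cocycle with $f_2=e^{-|x|^2}$. Since $T(F_v)$ acts
on $\fn^*$ by $\tau$, it acts on the cohomology by $\chi_v$. The group $\SL_2(\R)$ acts
trivially on this line.

Represent a generator by an eigenvector $z$ for $\mathrm{SO}(2)\times T(F_v)$, and put
$\Phi_{v,0}(g)=gz$. The derivative of $\Phi_{v,0}$ takes values in the coboundaries, and
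$C_v^0\to C_v^1$ is injective with closed image. So a unique $1$-form $\Phi'_v$ completes
$\Phi_{v,0}$ to a cocycle. If $\Phi'_v$ were zero, $z$ would be invariant under
$\SL_2(\R)$. It would then embed the standard representation $\fn$ in the unitary
representation $L^2(\C)$, which is impossible. Finally, $\Phi'_v$ takes values in the
$\chi_v$-isotypic subspace, where $\vartheta_v$ is injective.

\medskip\noindent\emph{A complex place.}
Choose $\tau\in\Sigma$ above $v$, and use \eqref{eq:linear} with $W_V=\C^2$ via $\tau$.
One half of $\fn$ acts by the $\partial/\partial\bar w_k$. The other half acts by linear
forms commuting with these operators, that is, by the $w_k$. Let $e_1^*,e_2^*$ be the dual
basis of $\C^2$, placed in degree $-1$. Up to a shift by $2$, the complex $C_v^\bullet$
consists of the Schwartz $(0,*)$-forms on $\C^2$ with values in
$\bigwedge^*(e_1^*,e_2^*)$. Its differential is $\bar\partial+\iota_w$, where $\iota_w$ is
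contraction with $w$. The element $k=t_Vg$ acts by the natural action multiplied by
$\det k/|\det k|=\tau(t)/\overline{\tau(t)}=\chi_v(t)$.

The factor of $\cX_T\times\cX$ at $v$ is the space of positive hermitian matrices $H$. The
element $\xi=\sum_{k,l}H_{kl}\bar w_le_k^*$ is invariant for the natural action. Put
\[
\Phi_v=\exp\bigl(-(d+\bar\partial+\iota_w)\xi\bigr).
\]
This is closed. It is Schwartz in $w$, since $\iota_w\xi=H(w,w)$. Its scalar component
$e^{-H(w,w)}$ is nonzero at $w=0$, whereas the scalar component of a coboundary vanishes
there. This proves (1). The component of $\Phi_v$ in $C_v^0$ is the coefficient of
$e_1^*\wedge e_2^*$, namely
\[
\pm e^{-H(w,w)}(\bar w_1\,dH_{11}+\bar w_2\,dH_{12})\wedge
(\bar w_1\,dH_{21}+\bar w_2\,dH_{22}).
\]
At $H=1$, write $dH_{11}=ds+dx$ and $dH_{22}=ds-dx$. The coefficients of
$ds\wedge dH_{21}$ and of $dx\wedge dH_{21}$ are both $\pm\bar w_1^2e^{-|w|^2}$. The average
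of this function against $\chi_v^{-1}$, evaluated at $(1,0)$, is
\[
\pm\int_{\C^\times}|t|^{-4}e^{-|t|^{-2}}\,d^\times t\neq0 .
\]

\medskip\noindent\emph{A place in case \textup{(C)}.}
We work at the base point, in the Fock model $\C[a,b]$, where $a^kb^l$ has weight $k-l$.
The variables can be scaled so that $\fn$ acts by $\partial_a$ and $b$, the antiholomorphic
tangent line of $\cX$ acts by $P=\partial_a^2-b^2$, and a generator of the Lie algebra of
$T(F_v)$ acts by $X=\partial_a\partial_b-ab$. The Koszul differential is
$\mathsf d=\partial_a\,\epsilon_1+b\,\epsilon_2$. On $\fn^*$, the operator $P$ is zero and
$X$ sends $\epsilon_1,\epsilon_2$ to $-\epsilon_2,-\epsilon_1$. The cocycle
$z=1\otimes\epsilon_2$ generates the cohomology, and
\[
Xz=-\mathsf d(a),\qquad Pz=-\mathsf d(b),\qquad Xb=Pa .
\]
So, with suitable signs, $z$ together with $\Phi_v''=a$ and $\Phi'_v=b\otimes P^*$ is a
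cocycle, where $P^*$ is the form dual to $P$. It has weight one, and it is odd under
$-1\in T(F_v)$. Hence it defines a homogeneous cocycle with values in $\omega$ that
transforms by $\chi_v$. In coordinates where the norm form is $xy$, the vectors $a$ and $b$
are multiples of $(x\pm y)e^{-\pi(x^2+y^2)}$. Their averages against the sign character,
evaluated at $(1,\pm1)$, are integrals of a positive function. \qed

\subsection{Proof of Proposition \ref{prop:classes}}

The generalised $\pi$-eigenspace in cohomology is cuspidal, and it is the tensor product of
$\pi_N$ with the relative Lie algebra cohomology of $\pi_\infty$. The same space is obtained
with compact supports, or with $\omega$ twisted by the ideal of the boundary. This follows
from strong multiplicity one together with \cite{Hd} in case (B), and with \cite{Hr,Su} in
case (C). Now $\pi$ is induced from $\pi^+$, and the spherical vectors away from $N$ lie in
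$\pi^+$. So $\cV\otimes\C$ is induced from the representation $\pi_N^+\otimes H_\infty^*$ of
$G^+(F_N)$. Part (1) follows from Proposition \ref{prop:cocycle}(2).

For (2), decompose the integral defining $\vartheta$ according to the $t_k$. On $Y_\Gamma$,
the form $\vartheta(\phi\otimes\Phi_c)$ is obtained by averaging
$\Xi(\phi_\psi\otimes\Phi_n)$ over the translations of the compact torus
$U'\backslash\cX_T$ and then contracting with $c$. Averaging does not change the cohomology
class. On translation-invariant forms, contraction with $c$ is the slant product. \qed

\section{Integral theta classes}\label{sec:integral}

In this section we lift $\theta^\an$ to integral cohomology, compatibly with changes of level
at an auxiliary prime.

\subsection{Setup on the spaces $Y_\Gamma$}

In case (C) the kernel will be constructed on the open Hilbert modular variety, which does not
detect the top degree. Call a degree $k$ \emph{visible} if we are in case (B), or if we are in
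case (C) and $k\leq n-1$. For $g\in G(\A_f)$, put $\Gamma_g=\SL_2(F)\cap gKg^{-1}$.

\begin{lemma}\label{lem:visible}
Fix $K$ and a visible degree $k$.
\begin{enumerate}
\item Let $g\in G(F_N)$ run over representatives for the components of $Y(K)$. The kernel of
$H^k(K,A)\to\prod_gH^k(Y_{\Gamma_g},\cF_A)$ is killed by a nonzero integer independent of the
$Z$-algebra $A$.
\item The kernel of the map from $H^k(Y_{\Gamma_g},\cF_{Z[1/q]})$ to the cohomology of the
complex manifold $Y_{\Gamma_g}$ with coefficients in $\cF_\C$ is killed by a nonzero integer
independent of $\fq\nmid N$ and of $g\in G(F_N)G(F_\fq)$.
\item In case \textup{(C)}, every holomorphic section of an algebraic vector bundle on
$Y_{\Gamma,\C}$ is algebraic.
\end{enumerate}
\end{lemma}

\begin{proof}
The $Y_{\Gamma_g}$ in (1) are finite coverings of the components of $Y(K)$. In case (C), the
same is true of suitable toroidal compactifications $X_{\Gamma_g}$. Any $g$ in (2) can be written
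as $\gamma g'\kappa$, where $\gamma\in\GL_2(\cO_F[1/Nq])$ has totally positive determinant, $g'$
is one of the finitely many representatives in (1), and $\kappa\in K$. So in (2) it suffices to
consider these representatives. Case (B) now follows from the trace map and the finite generation
of cohomology.

In case (C) we use Lan's higher Koecher principle \cite{La}. For every coefficient algebra $A$,
the map $H^k(X_{\Gamma,A},\omega)\to H^k(Y_{\Gamma,A},\omega)$ is bijective for $k<n-1$ and
injective for $k=n-1$. This gives (1). A torsion class of degree $k$ is the Bockstein of a class of
degree $k-1$. So the torsion of $H^k(Y_\Gamma,\omega)$ comes from $X_\Gamma$, and it is bounded.

For (2) and (3) it remains to show that, for a vector bundle $\mathcal E$ on $Y_{\Gamma,\C}$, the map
from algebraic to analytic cohomology is injective in degrees $\leq n-1$ and bijective in degrees
$<n-1$. Extend $\mathcal E$ to a coherent sheaf on the minimal compactification, embedded in
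$\mathbb P^d$. The boundary is a finite set. By GAGA and the five lemma, it suffices to check that the
comparison map on local cohomology at a cusp is injective in all degrees $j$, and bijective for $j<n$.
By analytic local duality \cite[Ch.~I]{BS}, the analytic group is the space of continuous functionals on
the stalk of $\mathcal Ext^{d-j}(\mathcal E,\Omega^d_{\mathbb P^d})$. By Grothendieck's local duality,
the algebraic group is the subspace of functionals killing a power of the maximal ideal. For $j<n$ the
stalk has finite length, since $\mathcal E$ is locally free on the smooth variety $Y_\Gamma$. The claim
follows.
\end{proof}

\subsection{Statement of the theorem}

In case (B), a sheaf on $Y_\Delta$ will mean a $\Delta$-module. In case (C), it will mean a
$U'$-equivariant \'etale sheaf on the scheme $Y_\Gamma$ over $Z[1/q]$. In both cases
\[
H^*(Y_\Delta,\cF)=H^*(U',\Z)\otimes H^*(Y_\Gamma,\cF),
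\]
so the slant product is defined integrally. For $\phi\in\cS(M_N)$ and $f\in\cS(F_\fq^2)$, let
$\phi\otimes f$ be their product with the standard functions at all other finite places.

\begin{theorem}\label{thm:integral}
After $\Phi$ is multiplied by a nonzero constant, every $\Qb$-valued function in $\cS(M_N)$ has a nonzero
integer multiple $\phi$ with the following property.

Let $\fq\nmid N$ be split. Let $\Delta=\Gamma\times U'$ fix $\phi$, where $\Gamma$ has level supported at
$N$ and $\fq$, and $\chi(U')=1$. Let $P$ be a finitely generated $\Delta$-stable group of $\Z$-valued
Schwartz functions on $F_\fq^2$. Then there is a morphism
\[
\theta:P\longrightarrow\cF_{Z[1/q]}[n]
\]
in the derived category of sheaves on $Y_\Delta$. These morphisms are compatible with shrinking $\Gamma$ and
with enlarging $P$. For $f\in P^\Delta$, the class $\theta(f)\in H^n(Y_\Delta,\cF_{Z[1/q]})$ has complex image
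$\theta^\an(\phi\otimes f)$.
\end{theorem}

The integer multiple does not depend on $\fq$. This is the source of the uniformity in Theorem
\ref{thm:main}.

\subsection{The abelian schemes}

Consider lattices $\Lambda\subset W$ that agree with $\cO_M^2$ away from $N$ and $\fq$, and satisfy
$E(\Lambda,\Lambda)\subset2\Z$. Those stable under $\Delta$ are cofinal among them. Put
$A_\Lambda=(W\otimes\R,J)/\Lambda$.

In case (B), the infinity type of an algebraic Hecke character is lifted from a CM subfield. So $\Sigma$ is
lifted from a CM type, and $A_\Lambda$ is isogenous to a power of a CM abelian variety. Such varieties have
potentially good reduction everywhere \cite{ST}. Hence $A_\Lambda$ is the complex fibre of an abelian scheme
over $S=\operatorname{Spec}Z[1/q]$, and all homomorphisms between these tori extend over $S$. In particular
$\Delta$ acts on $A_\Lambda$ if it stabilises $\Lambda$. We regard $\cF$ as $\cO_S$.

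In case (C), as $J$ varies, the $A_\Lambda$ form a family over $\cX$. It descends to $Y_\Gamma$ if $\Gamma$
stabilises $\Lambda$. This family is isogenous to the tensor product of the universal abelian scheme with
$\cO_M$ over $\cO_F$, by an isogeny whose degree is invertible in $Z[1/q]$. So it extends to an abelian scheme
over $S=Y_\Gamma$, on which $U'$ acts if it stabilises $\Lambda$.

In both cases, if $\Lambda$ and $\Gamma$ are standard at $\fq$, there is no need to invert $q$.

The form $E/2$ defines a symmetric homomorphism $A_\Lambda\to A_\Lambda^\vee$. Let $\cL_\Lambda$ be the pullback
of the Poincar\'e bundle along its graph. It is rigidified along the zero section, and it is compatible with the
isogenies $A_{\Lambda'}\to A_\Lambda$ and with the group actions. Its complex fibres have Appell--Humbert data
consisting of $E$ and the trivial semicharacter. So $\cL_\Lambda$ is nondegenerate of index $n$. The index is
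determined by a Hilbert polynomial \cite[\S16]{Mu}, so it is $n$ on every fibre of $\pr:A_\Lambda\to S$. Hence
$R^k\pr_*\cL_\Lambda=0$ for $k\neq n$, and
\[
\cN_\Lambda=R^n\pr_*\cL_\Lambda\otimes\cF
\]
is locally free. Restriction to the zero section gives a morphism
\begin{equation}\label{eq:zero}
\cN_\Lambda[-n]=R\pr_*\cL_\Lambda\otimes\cF\longrightarrow\cF .
\end{equation}
Using functorial resolutions, we regard it as a morphism in the derived category of sheaves on $Y_\Delta$. It is
compatible with shrinking $\Lambda$ and $\Gamma$.

\subsection{The complex fibre}

Let $\cS_\Lambda\subset\cS(\A_{M,f})$ be the finite-dimensional subspace fixed by $\varrho(w)$ for all $w$ in the
closure of $\Lambda$.

\begin{lemma}\label{lem:complex}
Over $\C$, the map $\phi\mapsto\phi\otimes\Phi_0$ identifies $\cN_\Lambda$ with $\cS_\Lambda\otimes\cO$, and
$\Delta$ acts on $\cS_\Lambda$ by $r$. If $\phi\in\cS_\Lambda$ is fixed by $\Delta$, its image under
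\eqref{eq:zero} is $\theta^\an(\phi)$.
\end{lemma}

\begin{proof}
Consider the smooth functions on the adelic Heisenberg group that are left invariant under its rational points and
have the standard central character. Fourier expansion along $0\oplus M$ shows that
$\varphi\mapsto\Xi(\varrho(\cdot)\varphi)$ is an isomorphism from $\cS(\A_M)$ onto this space \cite{We}. Since $\Xi$
is invariant, the rational points of $\SL_2\times T$ act through $r$. The functions that are right invariant under the
closure of $\Lambda$ are the smooth sections of the Appell--Humbert bundle $\cL_\Lambda$, for the appropriate sign in
the additive character. The $\bar\partial$-operator is given by the action of $\fn$.

Thus the fibrewise Dolbeault complex of $\cL_\Lambda$ is $\cS_\Lambda\otimes C^\bullet$. Restriction to the zero section
is $\Xi$ on $\cS_\Lambda\otimes C^0$, and is zero in positive degrees. In case (C), the Dolbeault complex of the total
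space is obtained by adding the $\bar\partial$-operator of $\cX$. Indeed the holomorphic bundle defined in this way agrees
with $\cL_\Lambda$ on the fibres and on the zero section, and hence everywhere.

The first assertion now follows from Proposition \ref{prop:cocycle}(1). The section is holomorphic in case (C) because
$\Phi$ is a cocycle. If $\phi$ is invariant, then $\phi\otimes\Phi$ is a $\Delta$-invariant cocycle in the double complex
computing
\[
H^n(Y_\Delta,R\pr_*\cL_\Lambda\otimes\cF)=H^0(Y_\Delta,\cN_\Lambda).
\]
It represents the section $\phi\otimes\Phi_0$, and its restriction to the zero section is $\Xi(\phi\otimes\Phi_n)$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:integral}}

We first show that the Heisenberg operators are integral. Let $w\in W_N\times W_\fq$, and take $\Lambda$ so small that $E$
is integral on $w\times\Lambda$. In case (C), shrink $\Gamma$ so that $w$ defines a torsion section of $A_\Lambda$. On the
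functions in the proof of Lemma \ref{lem:complex}, $\varrho(w)$ is right translation. It is therefore a lift to
$\cL_\Lambda$ of the translation by a torsion section. This lift has finite order $k$, because a multiple of $w$ lies in the
closure of $\Lambda$. In the theta group scheme of $\cL_\Lambda$, the lifts of this translation whose $k$-th power is trivial
form a $\mu_k$-torsor over $S$. The lift $\varrho(w)$ is a section of this finite scheme over the complex fibre. So it is
algebraic and defined over $\Qb$, and it extends over $S$ because $S$ is normal. Thus $\varrho(w)$ acts on $\cN_\Lambda$.

Next let $\phi_0$ be the characteristic function of $\widehat\cO_M$, and choose $\Lambda$ and $\Gamma$ standard away from $N$
and small enough at $N$. The line $\C\phi_0\subset\cS_\Lambda$ is the common fixed space of finitely many operators
$\varrho(w)$ with $w\in W_N$, taken from $\cO_{M,N}\oplus0$ and from the dual lattice in $0\oplus M_N$. It therefore defines a
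line subbundle of $\cN_\Lambda$ over $\Qb$.

In case (B), it follows at once that a complex multiple of $\phi_0$ is algebraic. In case (C), $\phi_0$ is a nowhere vanishing
holomorphic section of this line bundle, and it is algebraic by Lemma \ref{lem:visible}(3). Regular functions on $Y_\Gamma$ are
constant, so the space of sections is one-dimensional, and again a complex multiple of $\phi_0$ is defined over $\Qb$. In both
cases we rescale $\Phi$ so that $\phi_0$ is a section of $\cN_\Lambda$ over $Z$.

Every $\Qb$-valued function in $\cS(M_N)$ is a $\Qb$-linear combination of the $\varrho(w)\phi_0$ with $w\in W_N$. So it has an
integer multiple $\phi$ that is a section over $Z$, for $\Lambda$ and $\Gamma$ small enough at $N$. Now fix $\fq$. In the model
\eqref{eq:linear}, every $\Z$-valued Schwartz function $f$ is a $Z[1/q]$-linear combination of the $\varrho(w)1_\sL$ with
$w\in W_\fq$. Indeed, the characteristic function of a smaller lattice is an average of characters times $1_\sL$, and the remaining
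functions are sums of translates of these.

Hence, for a small enough $\Delta$-stable $\Lambda$, all the $\phi\otimes f$ with $f\in P$ are sections of $\cN_\Lambda$ over
$Z[1/q]$. In case (C) they are defined on a finite Galois covering of $Y_\Gamma$. The map $f\mapsto\phi\otimes f$ is
$\Delta$-equivariant, as can be checked over $\C$, so it defines a map of sheaves $P\to\cN_\Lambda$ on $Y_\Delta$. Let $\theta$ be
its composite with \eqref{eq:zero}. The compatibilities follow from those of \eqref{eq:zero}, and the complex image is given by
Lemma \ref{lem:complex}. \qed

\section{A trace identity at split primes}\label{sec:trace}

\subsection{Setup on bounded denominators}

It is convenient to treat all triples together. Put
\[
\sR=\Q\otimes\prod_{i=(\fq,p^\nu,\log)}Z/p^\nu .
\]
This is a nonzero $\Qb$-algebra. It is the product of two factors $\sR_{\mathrm s}$ and $\sR_{\mathrm{in}}$, corresponding to split
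and inert primes. The groups $H^*(K,-)$ are computed by a bounded complex of finite free modules over $\Z$ or $\Z[1/N]$, so
\[
\Q\otimes\prod_iH^*(K,Z/p^\nu)=H^*(K,\Qb)\otimes_{\Qb}\sR .
\]
A family of classes vanishes in this space exactly when a single nonzero integer kills all its members.

The family $D=(D_i)$ is thus an $\sR$-linear operator of degree one. It commutes with $\widehat G$. It also commutes with each
$T_{\mathfrak l}$: this is clear for the $D_i$ with $\fq\neq\mathfrak l$, and the remaining triples have bounded modulus. Hence $D$
acts on $\cV\otimes\sR$. Likewise, $\red=(\red_i)$ is an element of $\Hom(U,\sR)$.

\subsection{Statement of the trace identity}

For $\lambda\in\Hom(U,\C)$, let $\iota_\lambda$ be the contraction operator on $\bigwedge^*(U\otimes\C)$. By Proposition
\ref{prop:classes}(1), there is a unique $\widehat G$-equivariant operator on $\cV\otimes\C$ with
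\begin{equation}\label{eq:star}
\lambda\star\Theta(\phi,c)=(-1)^j\,\Theta(\phi,\iota_\lambda c)\qquad
\bigl(c\in\textstyle\bigwedge^jU\bigr).
\end{equation}
These operators define an action of the exterior algebra, and $\cV\otimes\C$ is freely generated by its part of degree $n-\delta$.

\begin{theorem}\label{thm:split}
Suppose that the degree $k+1$ is visible. Then $\lambda\star\cV^k\subset\cV^{k+1}$ for every $\lambda\in\Hom(U,\Qb)$, and
\[
Dx=\red\star\,x\qquad\text{for all }x\in\cV^k\otimes\sR_{\mathrm s}.
\]
\end{theorem}

The theorem comes from combining Theorem \ref{thm:integral} with the following local identity. Let $P$ be the group of $\Z$-valued
functions on $\sL/\varpi\sL=\F_\fq^2$. Let $(\gamma,u)\in\SL_2(\F_\fq)\times\F_\fq^\times$ act on $\F_\fq^2$ by $u\gamma$, as in
\eqref{eq:linear}. The line $h\sL/\varpi\sL=\F_\fq e_1$ is stabilised by $B\times\F_\fq^\times$, where $B$ is the upper triangular
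subgroup. On $B$ the Shimura class is $2\log a$, where $a$ is the upper left entry. Write $\log_\fQ$ for the class
$(\gamma,u)\mapsto\log u$.

\begin{proposition}\label{prop:local}
In $H^1(\SL_2(\F_\fq)\times\F_\fq^\times,P/p^\nu)$, we have
\[
\cor\,(\fS\cup1_{h\sL})=-2\log_\fQ\cup\,(1_\sL-1_{\varpi\sL}),
\]
where $\cor$ is the corestriction from $B\times\F_\fq^\times$.
\end{proposition}

\subsection{Proof of Proposition \ref{prop:local}}

Write $1_{h\sL}=1_{\varpi\sL}+f$, so that $f$ is the characteristic function of $\F_\fq^\times e_1$. The function $1_{\varpi\sL}$ is
invariant under the whole group. Since $q>3$, the group $\SL_2(\F_\fq)$ is perfect, so $\cor\fS=0$. The projection formula gives
$\cor(\fS\cup1_{\varpi\sL})=0$.

Define $\ell\in P/p^\nu$ by $\ell(xe_1)=\log x$ for $x\neq0$, and by zero elsewhere. For $(\gamma,u)\in B\times\F_\fq^\times$, we have
\[
(\gamma,u)\ell-\ell=-(\log a+\log u)\,f .
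\]
Hence $\fS\cup f=-2\log_\fQ\cup f$ in cohomology. The class $\log_\fQ$ is defined on the whole group, and the translates of $f$ add up to
the characteristic function $1_\sL-1_{\varpi\sL}$ of the nonzero vectors. The projection formula completes the proof. \qed

\subsection{Proof of Theorem \ref{thm:split}}

Let $\phi\in\cS(M_N)$ be $\Qb$-valued and let $c\in\bigwedge^jU$. The class $\Theta(\phi,c)$ is supported on the components of $Y(K)$
where $\eta\circ\det=1$. By the assumption on $N$ in \S\ref{ss:notation}, these are represented by elements $g\in G^+(F_N)$. Restricting a
class to the component of $g$ amounts to restricting its $g$-translate to the neutral component. By \eqref{eq:translate}, that translate is
$\Theta(\phi',c)$ for another $\Qb$-valued function $\phi'$.

Now \eqref{eq:restrict}, Theorem \ref{thm:integral} and Lemma \ref{lem:visible} show that $\Theta(\phi,c)$ is defined over $\Qb$ whenever its
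degree is visible. In these degrees $\cV$ is therefore spanned by the $\widehat G$-translates of such classes. The first assertion follows from
\eqref{eq:star}.

Both sides of the second assertion commute with $\widehat G$, so we may take $x=\Theta(\phi,c)$, with $k=n-j$. At split primes, both sides
vanish on the components where $\eta\circ\det=-1$. By Lemma \ref{lem:visible}(1) and translation by $G^+(F_N)$, it suffices to compare them on
$Y_\Gamma$, where $\Gamma=\SL_2(F)\cap K$ and $K$ is small.

We fix the following data, independently of the triple. Choose $U'$ and $\phi_\psi$ as in \eqref{eq:restrict}. After scaling $\phi$ and $c$, we may
assume that $c\in\bigwedge^jU'$ and that Theorem \ref{thm:integral} applies to $\phi_\psi$. We may also assume that $x$, and the classes
$\Theta(\phi,\iota_\lambda c)$ for $\lambda$ in a basis of $\Hom(U,\Z)$, come from classes in $H^*(K,Z)$. We fix such classes and denote them by the
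same symbols. Write $\approx$ for equality after multiplication by a nonzero integer independent of the triple.

Let $i$ be a triple with $\fq$ split, and put $\Gamma_0=\Gamma\cap\Gamma_h$. By strong approximation, $\Gamma$ surjects onto $\SL_2(\F_\fq)$. So
$Y_{\Gamma_0}\to Y_\Gamma$ is the pullback of $Y(K_0(\fq))\to Y(K)$, and
\[
D_ix|_{Y_\Gamma}=\cor_{\Gamma_0}^\Gamma\bigl(\fS\cup(hx)|_{Y_{\Gamma_0}}\bigr).
\]
By \eqref{eq:satake}, \eqref{eq:restrict} and Theorem \ref{thm:integral}, the classes $(hx)|_{Y_{\Gamma_h}}$ and
$\beta\cdot c\backslash\theta(1_{h\sL})$ on $Y_{\Gamma_h}$ have the same complex image. Lemma \ref{lem:visible}(2) gives
\[
(hx)|_{Y_{\Gamma_h}}\approx\beta\cdot c\backslash\theta(1_{h\sL}).
\]

Restrict this relation to $\Gamma_0$. By the compatibilities in Theorem \ref{thm:integral}, the class $\theta(1_{h\sL})$ is then the image of
$1_{h\sL}\in P$ under the pullback of the morphism $\theta:P\to\cF[n]$ defined on $Y_{\Gamma\times U'}$. Reduce this morphism modulo $p^\nu$. Being a
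morphism in the derived category, it commutes with corestriction and with cup products. Moving $\fS$ past $c$ introduces the sign $(-1)^j$. So
Proposition \ref{prop:local} gives
\begin{align*}
(-1)^jD_ix|_{Y_\Gamma}
&\approx\beta\cdot c\backslash\theta\bigl(\cor(\fS\cup1_{h\sL})\bigr)\\
&=-2\beta\cdot c\backslash\bigl(\log_\fQ\cup\,\theta(1_\sL-1_{\varpi\sL})\bigr)\\
&=-2\beta\cdot(\iota_\lambda c)\backslash\theta(1_\sL-1_{\varpi\sL}),
\end{align*}
where $\lambda\in\Hom(U,\Z)$ is any lift of $u\mapsto\log(u\bmod\fQ)$.

The last expression is the reduction of a class with coefficients in $Z[1/q]$. By \eqref{eq:satake} and \eqref{eq:restrict}, the complex image of that
class is
\[
2\Bigl(\frac{\alpha}{q}-\beta\Bigr)\,\Theta(\phi,\iota_\lambda c)|_{Y_\Gamma}.
\]
Apply Lemma \ref{lem:visible}(2) once more, in degree $k+1$, and use $q\equiv1\pmod{p^\nu}$. We obtain
\[
D_ix|_{Y_\Gamma}\approx(-1)^j\,2(\alpha-\beta)\,\Theta(\phi,\iota_\lambda c)|_{Y_\Gamma}.
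\]
Since $uu^\sigma=1$ on $U$, formula \eqref{eq:red} says that $\red_i=2(\alpha-\beta)\lambda$ modulo $p^\nu$. In view of \eqref{eq:star}, this is the
required identity. \qed

\section{Proof of the main theorem}\label{sec:proof}

It remains to treat the top degree in case (C), the inert primes, and the field of definition. All three rest on the fact that the split primes already
produce every functional on $U$.

\subsection{Reductions of units}

\begin{lemma}\label{lem:cheb}
There is an integer $m_0\geq1$ with the following property. For every prime power $p^\nu$ and every $\lambda\in\Hom(U,\Z)$, there are split triples
$i',i''$ of modulus $p^\nu$ and an element $b\in R$ such that
\[
m_0\lambda=b\,(\red_{i'}-\red_{i''})\qquad\text{in }\Hom(U,R/p^\nu).
\]
The primes of $i'$ and $i''$ can be chosen outside any given finite set.
\end{lemma}

\begin{proof}
In case (C) we may assume that $p\nmid N$, since otherwise $R/p^\nu=0$. View $\psi$ and $\psi^\sigma$ as Galois characters of $M$ with values in
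$(R/p^\nu)^\times$. Let $M'$ be the abelian extension of $M$ cut out by these characters and by $\mu_{p^\nu}$. Fix $\mu_{p^\nu}\simeq\Z/p^\nu$, and let
\[
\kappa:G_{M(\mu_{p^\nu})}\longrightarrow\Hom(U,\Z/p^\nu)
\]
be the Kummer homomorphism. Take a prime of $M$ of degree one with Frobenius $s\in G_{M(\mu_{p^\nu})}$, and let $\log$ be its power residue symbol. For the
resulting triple, $\red_i=2(\psi(s)-\psi^\sigma(s))\kappa(s)$. By Chebotarev's theorem, every $s$ gives a functional that arises from infinitely many split
primes.

We claim that $\kappa(G_{M'})$ contains $m_1\Hom(U,\Z/p^\nu)$, for some $m_1\geq1$ independent of $p^\nu$. Suppose that $u\in U$ is a $p^\nu$-th power in $M'$.
Its Kummer class is inflated from the abelian group $\Gal(M'/M)$. So it is killed by $a-1$ for every value $a$ of the cyclotomic character, and hence by the
number $w$ of roots of unity in $M$. Thus $u^w=v^{p^\nu}$, where $v$ is a unit of $M$ whose relative norm is a root of unity. The group $U$ has finite index $e$
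in the group of such units, and so $u^{we}\in U^{p^\nu}$. Kummer duality proves the claim, with $m_1=we$.

Next we find $s_0\in G_{M(\mu_{p^\nu})}$ such that $\psi(s_0)-\psi^\sigma(s_0)$ divides, in $R/p^\nu$, a positive integer $m_2$ independent of $p^\nu$. In case
(C), the extension $M(\mu_{p^\nu})/M$ is totally ramified above $p$, while $\psi/\psi^\sigma$ is nontrivial of finite order and unramified above $p$. So we may
choose $s_0$ with $(\psi/\psi^\sigma)(s_0)$ equal to a fixed nontrivial root of unity.

In case (B), the character $\psi/\psi^\sigma$ has infinite order. Choose a split prime $\mathfrak L\mathfrak L'$, not dividing $N$, for which
$\xi=\psi(\mathfrak L)/\psi(\mathfrak L')$ is not $\pm1$. If it is prime to $p$, take $s_0=\mathrm{Frob}_{\mathfrak L}\mathrm{Frob}_{\mathfrak L'}^{-1}$. This
element fixes $\mu_{p^\nu}$, and $\psi(s_0)-\psi^\sigma(s_0)=\xi-\xi^{-1}$. Two such primes of different residue characteristics suffice for all $p$.

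Finally choose $s_1\in G_{M'}$ with $\kappa(s_1)=m_1\lambda$. Let $i'$ and $i''$ correspond to $s_0s_1$ and $s_0$. Then
\[
\red_{i'}-\red_{i''}=2(\psi(s_0)-\psi^\sigma(s_0))\,m_1\lambda,
\]
and the lemma holds with $m_0=2m_1m_2$.
\end{proof}

\subsection{Symmetries of the derived Hecke operators}

Let $\tw$ be multiplication by the locally constant function $\eta\circ\det$. It preserves $\cV$, because $\pi\otimes\eta\simeq\pi$.

Let $\chi_\pi$ be the finite order part of the central character of $\pi$. Define $\langle x,y\rangle$ as the integral of $x\cup y$ against
$\chi_\pi^{-1}\circ\det$, multiplied by the volume of the level. In case (B) the integral is that of Poincar\'e duality, with $x$ lifted to compactly supported
cohomology. In case (C) it is that of Serre duality, with $x$ lifted to a class vanishing along the boundary, and we use the Kodaira--Spencer isomorphism. The
contragredient of $\pi$ is its twist by the inverse of its central character, so this pairing is nondegenerate on $\cV$.

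\begin{lemma}\label{lem:formal}
\begin{enumerate}
\item If $i$ and $i'$ have the same modulus and different primes, then $D_iD_{i'}=-D_{i'}D_i$.
\item We have $D_i\circ\tw=\eta(\fq)\,\tw\circ D_i$.
\item For $x\in\cV^k$ and $y\in\cV$, we have $\langle Dx,y\rangle=(-1)^{k+1}\langle x,Dy\rangle$.
\end{enumerate}
\end{lemma}

\begin{proof}
The two composites in (1) are given by the same correspondence of level $K_0(\fq\fq')$, with the two Shimura classes multiplied in opposite orders. Part (2) holds
because $\eta(\det h)=\eta(\fq)$.

For (3), use the projection formula to write $\langle D_ix,y\rangle$ as the integral of $\fS\cup hx\cup y$ against $\chi_\pi^{-1}\circ\det$ at level $K_0(\fq)$.
Translate by $w=\left(\begin{smallmatrix}0&1\\\varpi&0\end{smallmatrix}\right)$, which normalises $K_0(\fq)$ and sends $\fS$ to $-\fS$. Since $w\in hK$ and
$wh\in\varpi K$, this replaces $y$ by $hy$ and $hx$ by $\chi_\pi(\varpi)x$. It also multiplies $\chi_\pi^{-1}\circ\det$ by $\chi_\pi(\varpi)^{-1}$. In case (C) these
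statements hold up to powers of $q$, which are $1$ modulo $p^\nu$. The result is the integral of $-\fS\cup x\cup hy$, which is $(-1)^{k+1}\langle x,D_iy\rangle$.
\end{proof}

\subsection{The split primes in all degrees}

\begin{proposition}\label{prop:allsplit}
There is a $\widehat G$-equivariant action $\star$ of $\bigwedge^*\Hom(U,\Qb)$ on $\cV$, for which $\cV$ is freely generated by $\cV^{n-\delta}$, such that
$D=\red\star$ on $\cV\otimes\sR_{\mathrm s}$. The operators $\lambda\star$ commute with $\tw$, satisfy the relation of Lemma \ref{lem:formal}\textup{(3)}, and
anticommute with $D$ on $\cV\otimes\sR$.
\end{proposition}

\begin{proof}
In case (B), take the action of Theorem \ref{thm:split}. In case (C), use that action on $\cV^k$ for $k\leq n-2$. This range includes $k=0$, since $n\geq2$. On
$\cV^{n-1}$, define $\lambda\star$ instead by
\[
\langle\lambda\star x,y\rangle=(-1)^n\langle x,\lambda\star y\rangle\qquad(y\in\cV^0).
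\]
This operator is defined over $\Qb$ and commutes with $\widehat G$. By Lemma \ref{lem:formal}(3), the identity $D=\red\star$ on $\cV\otimes\sR_{\mathrm s}$ now holds in
every degree.

Let $\lambda\in\Hom(U,\Z)$. For each triple $i$, apply Lemma \ref{lem:cheb} with the modulus of $i$, choosing the primes of $i'$ and $i''$ different from that of $i$.
The identity just proved is uniform over all split triples. It therefore gives
\begin{equation}\label{eq:recover}
m_0\,\lambda\star{}=\bigl(b_i(D_{i'}-D_{i''})\bigr)_i\qquad\text{on }\cV\otimes\sR .
\end{equation}
By Lemma \ref{lem:formal}, the right side anticommutes with $D$, commutes with $\tw$, and satisfies the adjointness relation. For two functionals we may use disjoint sets
of primes, so the operators $\lambda\star$ also anticommute with each other. Since $\sR\neq0$, identities between operators defined over $\Qb$ may be checked after
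tensoring with $\sR$. So $\star$ is an action of the exterior algebra with the stated symmetries.

Freeness is known from \eqref{eq:star}, except in degree $n$ in case (C). Let $\lambda_1,\dots,\lambda_n$ be a basis of $\Hom(U,\Qb)$, and suppose that their product kills
$x\in\cV^0$. Then $x'=(\lambda_2\cdots\lambda_n)\star x$ is killed by every $\lambda_k$. By adjointness it is orthogonal to $\sum_k\lambda_k\star\cV^0=\cV^1$. So $x'=0$, and
hence $x=0$. Thus the product maps $\cV^0$ injectively to $\cV^n$, and these spaces have the same dimension at each level.
\end{proof}

\subsection{The inert primes}

\begin{proposition}\label{prop:inert}
The operator $D$ vanishes on $\cV\otimes\sR_{\mathrm{in}}$.
\end{proposition}

\begin{proof}
In case (B), decompose $\cV=\bigoplus_\epsilon\cV_\epsilon$ according to the characters $\epsilon$ of $\pi_0(G(F_\infty))$. Write $-\epsilon$ for the character obtained by
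changing the sign of $\epsilon$ at every real place. In case (C), take a single summand and put $-\epsilon=\epsilon$.

By Proposition \ref{prop:classes}(1), each $\cV_\epsilon^{n-\delta}$ is an absolutely irreducible admissible representation of $G(F_N)$. The operator $D$ maps it equivariantly to
\[
\cV_\epsilon^{n-\delta+1}\otimes\sR_{\mathrm{in}}
=\Hom(U,\sR_{\mathrm{in}})\otimes\cV_\epsilon^{n-\delta}.
\]
By Schur's lemma, $D$ agrees on $\cV_\epsilon^{n-\delta}$ with $\lambda_\epsilon\star$, for a unique $\lambda_\epsilon\in\Hom(U,\sR_{\mathrm{in}})$. Both operators anticommute with the
action $\star$, so they agree on all of $\cV_\epsilon$.

In case (B), $\eta$ is nontrivial at every real place. So in both cases $\tw$ maps $\cV_\epsilon$ isomorphically onto $\cV_{-\epsilon}$. It commutes with $\star$, and it anticommutes
with $D$ at inert primes. Hence
\[
\lambda_{-\epsilon}=-\lambda_\epsilon .
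\]
This finishes case (C). In case (B), the generator of $\pi_0$ at each real place reverses the orientation of $Y(K)$, and $\chi_\pi$ is trivial at infinity. So $\langle\ ,\ \rangle$ pairs
$\cV_\epsilon$ perfectly with $\cV_{-\epsilon}$. For $x\in\cV_\epsilon^k$ and $y\in\cV_{-\epsilon}$, adjointness gives
\[
\langle\lambda_\epsilon\star x,y\rangle=(-1)^{k+1}\langle x,Dy\rangle
=(-1)^{k+1}\langle x,\lambda_{-\epsilon}\star y\rangle
=\langle\lambda_{-\epsilon}\star x,y\rangle .
\]
Thus $\lambda_{-\epsilon}=\lambda_\epsilon$ as well, and $\lambda_\epsilon=0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Since $\red$ vanishes at inert primes, Propositions \ref{prop:allsplit} and \ref{prop:inert} show that
\begin{equation}\label{eq:final}
D=\red\star\qquad\text{on }\cV\otimes\sR .
\end{equation}

Fix $K$. Any action satisfying Conjecture \ref{conj}, over $L$ or over a finite extension of $L$, satisfies \eqref{eq:final} at level $K$. It is then given by \eqref{eq:recover}, which
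proves uniqueness. The families $D$ and $\red$ are defined over $R$, so each conjugate of $\star$ under $\Gal(\Qb/L)$ also satisfies \eqref{eq:final}. Hence $\star$ is defined over $L$.
Freeness over $L$ follows from freeness over $\Qb$.

Finally, let $u_1,\dots,u_\delta$ be a basis of $U$, with dual basis $\lambda_1,\dots,\lambda_\delta$. Let $x$ be a class as in Conjecture \ref{conj}. Choose $m_1\geq1$ and classes
$y_k\in H^*(K,R)$ with images $m_1\lambda_k\star x$. By \eqref{eq:final} and the faithful flatness of $Z$ over $R$, a single integer $m_2\geq1$ kills
\[
m_1D_i(x)-\sum_k\red_i(u_k)\,y_k\in H^*(K,R/p^\nu)
\]
for all triples $i$. If $\lambda$ lifts $\red_i$, then $y=m_2\sum_k\lambda(u_k)y_k$ has image $m_1m_2\lambda\star x$, and it reduces to $m_1m_2D_i(x)$. The classes $x$ form a finitely
generated $R$-module, so one integer $m$ works for all of them. \qed

\end{document}
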